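\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsthm,amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\kl}{\mathrm{kl}}
\newcommand{\pN}{p_{\mathrm N}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Ferromagnetic order off the Nishimori line in the planar $\pm J$ model,\\ up to the multicritical point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

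\begin{abstract}
We consider the Ising model on $\Z^2$ with independent couplings, each equal to $-1$ with probability $p$ and to $+1$ otherwise. On the Nishimori line, where the temperature is tuned to $p$, the model is ferromagnetic below a threshold $\pN$. Nishimori (1981) showed that above $\pN$ it is not ferromagnetic at any temperature. Away from the line, order has been established only for small $p$. We prove that the ferromagnetic phase contains an \emph{open neighborhood} of the whole segment $0<p<\pN$ of the line. In this neighborhood the magnetization is smooth, truncated correlations decay exponentially, and there are exactly two translation-covariant pure states. It also follows that the maximum-likelihood decoder of the toric code tolerates a slightly wrong error rate at every $p<\pN$. The proof first shows, by an entropy argument, that a single frustrated face is exponentially easy to detect throughout the ordered segment. It then transfers this estimate to nearby temperatures by exchanging contours between replicas.
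\end{abstract}

\section{Introduction and main results}

This paper is about the phase diagram of the \emph{$\pm J$ model}, an Ising ferromagnet in which a random fraction $p$ of the bonds has been made antiferromagnetic. It is the basic model of a frustrated magnet. It also governs the recovery of signs from noisy pairwise comparisons~\cite{AMMSS} and the decoding of the toric code~\cite{DKLP}.

Frustration removes the correlation inequalities on which the theory of ferromagnets rests. The main substitute is a gauge symmetry found by Nishimori~\cite{Nis81,NisBook}. Along one curve of the phase diagram, the Nishimori line, it turns the Gibbs measure into a Bayesian posterior. This gives monotonicity along the line, hence a threshold $\pN$, and it excludes ferromagnetism at every temperature when $p>\pN$. In the accepted picture~\cite{LDH,PPV}, the ferromagnetic phase is a two-dimensional region, and the line runs through its interior until it exits at $p=\pN$, the multicritical point.

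To our knowledge, this picture has been confirmed only for small $p$, where a Peierls argument applies~\cite{ARS,HM,CCF}. The gauge symmetry bounds the magnetization off the line from above but not from below. For larger $p$, existing results therefore leave open that order requires exact tuning of the temperature. The question we address is the following.
\begin{quote}
Does ferromagnetic order survive a change of temperature at \emph{every} disorder strength below the multicritical point?
\end{quote}
We show that it does on the square lattice, and we describe the Gibbs states in the resulting region. No formula for $\pN$ is known, and there is no small parameter near it. The proof starts only from the fact that the magnetization on the line is not zero.

Let us define the model. Under $\P_p$, with $p\in(0,\frac12)$, the couplings $J_e\in\{\pm1\}$ on the edges of $\Z^2$ are independent and $\P_p(J_e=-1)=p$. For a finite rectangle $\Lambda\subset\Z^2$, let $E_\Lambda$ be the set of edges with at least one endpoint in $\Lambda$. The Gibbs measure with plus boundary condition is
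\begin{equation}\label{eq:gibbs}
\mu^+_{\Lambda,\beta}(\sigma)\ \propto\ \exp\Big(\beta\sum_{xy\in E_\Lambda}J_{xy}\sigma_x\sigma_y\Big),\qquad \sigma\in\{\pm1\}^{\Z^2},\quad \sigma\equiv+1 \text{ off }\Lambda ,
\end{equation}
and $\langle\cdot\rangle_{\Lambda,\beta}$ denotes its expectation. With $\Lambda_n=[-n,n]^2\cap\Z^2$, the spontaneous magnetization is
\[
m(p,\beta):=\liminf_{n\to\infty}\E_p\langle\sigma_0\rangle_{\Lambda_n,\beta}.
\]
The Nishimori line and its threshold are given by
\begin{equation}\label{eq:pN}
\beta_p:=\frac12\log\frac{1-p}{p},\qquad \pN:=\sup\{p: m(p,\beta_p)>0\}.
\end{equation}
It is known that $0<\pN<\frac12$, and simulations give $\pN\simeq0.1092$~\cite{PPV}. A \emph{translation-covariant Gibbs state} is a measurable map that commutes with translations and assigns to almost every $J$ a Gibbs measure for the couplings $J$.

\begin{theorem}\label{thm:main}
There is an open set $\cU\subset(0,\frac12)\times(0,\infty)$ containing $\{(p,\beta_p):0<p<\pN\}$ such that $m$ is strictly positive and infinitely differentiable on $\cU$. Moreover, for every $(p,\beta)\in\cU$:
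\begin{enumerate}
\item Almost surely, $\mu^+_{\Lambda_n,\beta}$ converges to an extremal Gibbs measure $\mu^+$. There are $c,C>0$ such that for all $x,y\in\Z^2$,
\[
\E_p\big|\mu^+(\sigma_x\sigma_y)-\mu^+(\sigma_x)\mu^+(\sigma_y)\big|\le Ce^{-c|x-y|}.
\]
\item The state $\mu^+$ is translation-covariant. Every translation-covariant Gibbs state is almost surely a convex combination of $\mu^+$ and its image $\mu^-$ under $\sigma\mapsto-\sigma$.
\end{enumerate}
\end{theorem}

By item 1 and the ergodic theorem, the overlap of two independent samples from $\mu^+$ converges to a constant. So there is no phase in $\cU$ that mixes ferromagnetism with replica symmetry breaking. Nishimori's inequality $|\E_p\langle\sigma_0\rangle_{\Lambda,\beta}|^2\le\E_p\langle\sigma_0\rangle_{\Lambda,\beta_p}$ gives $m(p,\beta)=0$ for all $p>\pN$, and we obtain the exact extent of the ferromagnetic phase in $p$.

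\begin{corollary}
The interior of $\{(p,\beta):m(p,\beta)>0\}$ projects exactly onto the interval $0<p<\pN$, and the point $(\pN,\beta_{\pN})$ lies on its boundary.
\end{corollary}

Our second result concerns the cost of a domain wall. On the $n\times n$ torus, let $Z_0$ be the partition function at inverse temperature $\beta$ with periodic boundary conditions. Let $Z_1,Z_2,Z_3$ be the partition functions that are antiperiodic in one or both directions.

\begin{theorem}\label{thm:torus}
For every $(p,\beta)\in\cU$ there are $c,C>0$ such that for all $n$,
\[
\P_p\big(Z_1+Z_2+Z_3\ge e^{-cn}Z_0\big)\le Ce^{-cn}.
\]
\end{theorem}

For the toric code with independent bit flips of rate $p$, the maximum-likelihood decoder that assumes the rate $\hat p$ succeeds when $Z_0$ is the largest of the four partition functions at $\beta=\beta_{\hat p}$~\cite{DKLP}. Its failure probability is thus exponentially small for every $p<\pN$ and all $\hat p$ in an open interval around $p$.

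Theorems~\ref{thm:main} and~\ref{thm:torus} are deduced in Section~\ref{sec:deduction} from two estimates stated in Section~\ref{sec:replicas}.

\section{Discussion and related work}

\noindent\textbf{Order off the line.}
The classical results~\cite{ARS,HM,CCF} rest on contour estimates and require the antiferromagnetic bonds to be rare or weak. For comparison with $\pN$, counting self-avoiding contours reaches $p\simeq0.037$~\cite{DKLP}. Pei~\cite{Pei} recently proved order in a window of temperatures around the line, followed by reentrance, on a decorated lattice at $p=0.0009$. His results do not cover $\Z^2$. On the line itself, Nishimori and Sherrington~\cite{NS} showed that the overlap and the magnetization have the same law, and argued from this that replica symmetry is unbroken there. Mismatched decoding and inference are studied numerically and by physics methods in~\cite{AEBWM,SWJY}.

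\smallskip\noindent\textbf{Order on the line.}
Abb\'e, Massouli\'e, Montanari, Sly and Srivastava~\cite{AMMSS} and Garban and Spencer~\cite{GS} obtain order at low noise by constructing estimators. This method bounds the posterior from below and does not apply to other Gibbs measures. Information percolation~\cite{AB,PW} gives $(1-2\pN)^2\ge\frac12$. El Alaoui~\cite{EA} reaches an implicitly defined threshold in a model with Gaussian side information, assuming a regularity property of the free energy. As in that paper, we attach signs to overlapping blocks and compare them on the overlaps, and we use a free energy argument valid at almost every parameter. We need neither side information nor a regularity assumption. For the locality of posteriors on amenable graphs with side information, see also~\cite{EAM}.

\smallskip\noindent\textbf{Sharpness in the ordered phase.}
Our first step passes from positive magnetization to an exponential estimate. For percolation this is the theorem of Grimmett and Marstrand~\cite{GM}, recently extended to transitive graphs in~\cite{DERST}. For the Ising ferromagnet it is due to Lebowitz and Pfister~\cite{LP} and Bodineau~\cite{Bod}. We keep the idea of sprinkling, but replace correlation inequalities by tools from information theory. These are a sequential coupling in the style of Marton~\cite{Mar}, the strong data processing inequality~\cite{AG}, and pinning~\cite{Mon}.

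\smallskip\noindent\textbf{Exchanging replicas.}
Our second step exchanges two configurations where they disagree. This device underlies van den Berg's uniqueness criterion~\cite{vdB}, Houdayer's algorithm~\cite{Hou} and Sheffield's cluster swapping~\cite{She}. Lemma~\ref{lem:switch} is a relative of the switching lemma for random currents~\cite{Aiz}; see~\cite{EHL} for a recent variant. We apply the exchange to replicas at \emph{different} temperatures, and add auxiliary replicas to control its cost.

\smallskip\noindent\textbf{What is not proved.}
The width of $\cU$ is not explicit, and we say nothing about $p=\pN$ itself. The second step uses that domain walls are curves, so the question remains open in dimension $d\ge3$.

\paragraph{Organization.}
Section~\ref{sec:replicas} states the two key estimates and derives the main results from them. Section~\ref{sec:exchange} contains the exchange argument. Sections~\ref{sec:gauge}, \ref{sec:labels} and~\ref{sec:regular} contain the analysis on the line.

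\paragraph{Notation.}
Distances are in the $\ell_\infty$ norm, and faces of $\Z^2$ are identified with their centers. We write $H$ for entropy, $I$ for mutual information, and $\kl(a\|b)$ for the relative entropy between Bernoulli laws. The relative entropy of the law of $J$ with respect to $\P_p$ is $\KL(J\|\P_p)$. Its average over the conditional laws given $W$ is $\KL(J|W\,\|\P_p)$, so that
\begin{equation}\label{eq:cond}
\KL(J|W\,\|\P_p)=\KL(J\|\P_p)+I(J;W)\le \KL(J\|\P_p)+H(W).
\end{equation}
We often use the variational inequality
\begin{equation}\label{eq:DV}
\E_Q T\le \KL(Q\|P)+\log\E_P e^{T}.
\end{equation}
The constants $c,C>0$ may change from line to line.

\section{Replicas and contours}\label{sec:replicas}

We regard a spin configuration as a second set of couplings. For $\sigma\in\{\pm1\}^{\Z^2}$ let $J^\sigma_{xy}=J_{xy}\sigma_x\sigma_y$. The \emph{frustration} $F(J)_v$ of a face $v$ is the product of the four couplings around it. Since the complement of a rectangle is connected, the \emph{class} of $J$ in $\Lambda$ has two descriptions:
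\[
[J]_\Lambda:=\{J^\sigma:\sigma\equiv+1\text{ off }\Lambda\}=\{K: K=J\text{ off }E_\Lambda,\ F(K)=F(J)\}.
\]
A \emph{$\beta$-replica} of $J$ in $\Lambda$ is a random $K\in[J]_\Lambda$ with probability proportional to $\exp(\beta\sum_{e\in E_\Lambda}K_e)$. Equivalently, $K=J^\sigma$ with $\sigma\sim\mu^+_{\Lambda,\beta}$. Its law depends on $J$ only through $[J]_\Lambda$. Nishimori's symmetry takes the following form:
\begin{equation}\label{eq:nishimori}
\text{under $\P_p$, the law of $J$ given $[J]_\Lambda$ is that of a $\beta_p$-replica.}
\end{equation}
On a torus we define replicas in the same way, with the class $\{K:F(K)=F(J)\}$.

Let $\Delta(J,K)=\{e:J_e\ne K_e\}$. We view it as a subgraph of the dual lattice, each edge joining the two faces that it borders. If $F(J)=F(K)$, all its degrees are even. Its connected components are called \emph{contours}.

Let $B_L(v)$ be the set of faces within distance $L$ of $v$, and let $o$ be the face $[0,1]^2$. Let $\pi$ be the law under $\P_p$ of the frustrations in $B_L(o)$. For a pattern $y$ of frustrations, let $y^o$ be the same pattern with the sign at $o$ reversed. The affinity
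\begin{equation}\label{eq:phi}
\varphi_L(p):=\sum_y\sqrt{\pi(y)\pi(y^o)}
\end{equation}
is small when the frustration of $o$ can be inferred from that of the other faces in $B_L(o)$. Our first estimate says that this happens throughout the ordered segment.

\begin{theorem}\label{thm:affinity}
For every $p<\pN$ there are $c,C>0$ such that $\varphi_L(p)\le Ce^{-cL}$ for all $L$.
\end{theorem}

The second estimate turns this into a bound on contours at nearby temperatures.

\begin{theorem}\label{thm:contours}
Suppose that $\varphi_L(p_0)$ decays faster than every power of $L$. Then there are a neighborhood of $(p_0,\beta_{p_0})$ and constants $c,C>0$ such that the following holds for all $(p,\beta)$ in that neighborhood. Let $J\sim\P_p$, and let $K,K'$ be conditionally independent $\beta$-replicas of $J$ in rectangles $\Lambda\subseteq\Lambda'$. For a nonempty finite connected set $S$ of faces, let $T_S$ be the total number of edges in the contours of $\Delta(K,K')$ that meet $S$. Then
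\[
\P(T_S\ge k)\le e^{C|S|-ck}\qquad\text{for all }k.
\]
The same bound holds for the contours of $\Delta(J,K)$, and for replicas on every sufficiently large torus.
\end{theorem}

\subsection{An overview of the proof}

For Theorem~\ref{thm:affinity}, suppose that the affinity is not small. Then there is a pair $(J,K)$ of nearly typical configurations whose frustrations differ only at $o$. Away from $o$ they are locally gauge equivalent. Positive magnetization lets us define a label $U_x=\pm1$, which records whether the gauge transformation preserves or reverses the order near $x$. The labels change sign along a loop around $o$, so a wall must run from $o$ to the boundary. We need to show that this wall costs relative entropy proportional to its length.

A wall at a known position is costly, because neighboring labels typically agree. The difficulty is that the position is random, and the wall could pass only through the rare places where labels are unreliable. The main observation is that the labels can still be recovered after extra noise is added to $J$. Noise destroys a fixed fraction of all information, so the joint entropy of the labels is at most a constant times the cost of the pair, up to a small error. Revealing a few labels therefore makes the others nearly deterministic. This locates the wall more precisely by a large factor, while it multiplies the cost by a fixed constant. Iterating over scales gives the required lower bound.

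For Theorem~\ref{thm:contours}, a switching identity first bounds long contours on the line in terms of $\varphi_L$. Changing $\beta$ then changes the measure by a factor exponential in the volume, so the two measures cannot be compared directly. Instead, we exchange a $\beta$-replica with a $\beta_p$-replica along contours, at a price exponential only in the length of these contours. A face is called bad if a long contour of \emph{any} pair of replicas passes through it. With this definition, the contours to be exchanged stay near the cluster of bad faces whose probability we are estimating.

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:torus}}\label{sec:deduction}

Fix $p_0<\pN$. By Theorem~\ref{thm:affinity}, Theorem~\ref{thm:contours} applies on a small closed rectangle of parameters centered at $(p_0,\beta_{p_0})$. We prove all claims in a neighborhood of this point, and take $\cU$ to be the union of these neighborhoods.

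\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\sigma\sim\mu^+_{\Lambda,\beta}$ and $\sigma'\sim\mu^+_{\Lambda',\beta}$ be independent given $J$, where $\Lambda\subseteq\Lambda'$. Let $\mathcal C(x)$ be the connected component of $x$ in $\{\sigma\ne\sigma'\}$, empty if $\sigma_x=\sigma'_x$. Its outer boundary is a dual circuit in $\Delta(J^\sigma,J^{\sigma'})$ that surrounds $x$. If $\mathcal C(x)$ has diameter at least $k$ and the circuit visits the face $v$, then its length is at least $\max(k,|v-x|)$. Summing Theorem~\ref{thm:contours} over $S=\{v\}$ gives
\[
\P\big(\operatorname{diam}\mathcal C(x)\ge k\big)\le Ce^{-ck}.
\]
Let $f$ depend on the spins in a finite set $A$, with $|f|\le1$. On the event that $\bigcup_{x\in A}\mathcal C(x)\subseteq\Lambda$, exchanging $\sigma$ and $\sigma'$ on this set is a measure-preserving involution. It interchanges $f(\sigma)$ and $f(\sigma')$. Hence
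\begin{equation}\label{eq:mix1}
\E_p\big|\langle f\rangle_{\Lambda,\beta}-\langle f\rangle_{\Lambda',\beta}\big|\le C|A|e^{-c\operatorname{dist}(A,\Lambda^c)} .
\end{equation}
For $\Lambda=\Lambda'$, the same involution applied to $(f(\sigma)-f(\sigma'))h(\sigma)$ gives
\begin{equation}\label{eq:mix2}
\E_p\sup_h\big|\langle fh\rangle_{\Lambda,\beta}-\langle f\rangle_{\Lambda,\beta}\langle h\rangle_{\Lambda,\beta}\big|\le C|A|e^{-ck},
\end{equation}
where $h$ ranges over functions bounded by $1$ of the spins at distance more than $k$ from $A$.

By~\eqref{eq:mix1}, $\mu^+_{\Lambda_n,\beta}$ converges almost surely, and translated boxes give the same limit. So the limit $\mu^+$ is translation-covariant. By Fatou's lemma~\eqref{eq:mix2} holds for $\mu^+$. This gives the decay of correlations, and letting $k\to\infty$ shows that $\mu^+$ has a trivial tail. Item 1 follows.

Next let $m_n(p,\beta)=\E_p\langle\sigma_0\rangle_{\Lambda_n,\beta}$. On our rectangle of parameters, direct differentiation gives $\|m_n\|_{C^j}\le C_jn^{2j}$, while $\|m_{n+1}-m_n\|_{C^0}\le Ce^{-cn}$ by~\eqref{eq:mix1}. The interpolation inequality $\|u\|_{C^j}^2\le C_j\|u\|_{C^0}\|u\|_{C^{2j}}$ shows that $m_n$ converges in every $C^j$. Thus $m$ is smooth. We have $m(p_0,\beta_{p_0})>0$ by monotonicity along the line (see Lemma~\ref{lem:gauge}), so $m>0$ in a neighborhood of this point.

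For item 2, let $\nu$ be a translation-covariant Gibbs state. Draw $\sigma\sim\mu^+_{\Lambda_n,\beta}$ and $\sigma'\sim\nu$ independently given $J$. Let $\sigma''$ equal $\sigma'$ on $\Lambda_n$ and $+1$ elsewhere. Its conditional law has density at most $e^{Cn}$ with respect to $\mu^+_{\Lambda_n,\beta}$. Let $S$ be the ring of faces with corners both inside and outside $\Lambda_n$. For the contours of $\Delta(J^\sigma,J^{\sigma''})$, Theorem~\ref{thm:contours} yields $\P(T_S\ge k)\le e^{Cn-ck}$, so $\E T_S\le Cn$.

An even local function $f$ is a function of the products $\sigma_u\sigma_v$ over the edges of some rectangle $A$. Let $f_x$ be its translate by $x$, with $x+A\subseteq\Lambda_n$. Suppose that no contour through an edge of $x+A$ meets $S$. Multiply both $\sigma$ and $\sigma'$ by the sign function that equals $+1$ off $\Lambda_n$ and changes sign exactly across the contours through the edges of $x+A$. This involution conserves the sum of the two energies, so it preserves the joint law. It interchanges $f_x(\sigma)$ and $f_x(\sigma')$. Therefore
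\[
\sum_{x:\,x+A\subseteq\Lambda_n}\E_p\big|\nu(f_x)-\langle f_x\rangle_{\Lambda_n,\beta}\big|\le C_f\,\E T_S\le C_f\, n .
\]
With~\eqref{eq:mix1} and covariance, this gives $\E_p|\nu(f)-\mu^+(f)|\le C_f/n$ for all large $n$. So $\nu$ and $\mu^+$ agree on even functions, which means that $\nu$ and its spin flip add up to $\mu^++\mu^-$. Item 2 follows from the uniqueness of the decomposition into extremal Gibbs measures.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
On the torus the class of $J$ consists of four gauge orbits. They are indexed by the homology class of $\Delta(J,K)$ and have weights $Z_0,\dots,Z_3$. If the homology class is not trivial, some contour has at least $n$ edges. Theorem~\ref{thm:contours} and a union bound over faces give
\[
\E_p\Big[\frac{Z_1+Z_2+Z_3}{Z_0+Z_1+Z_2+Z_3}\Big]\le Cn^2e^{-cn}.
\]
The claim follows from Markov's inequality, with a smaller $c$.
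\end{proof}

\section{The exchange scheme}\label{sec:exchange}

In this section we prove Theorem~\ref{thm:contours}. The arguments are the same in the plane and on a torus whose side is large compared to $L$. We say that a pair $(J,K)$ has an \emph{arm} at the face $v$ if $\Delta(J,K)$ contains a path from $v$ to a face at distance $L+1$.

\subsection{Arms on the line}

\begin{lemma}\label{lem:switch}
Let $J\sim\P_p$ and let $K$ be a $\beta_p$-replica of $J$ in $\Lambda$. If the faces $v_1,\dots,v_n$ are at mutual distances greater than $2L+2$, then
\[
\P\big((J,K)\text{ has an arm at each }v_i\big)\le\big(8(L+1)\varphi_L(p)\big)^n .
\]
\end{lemma}

\begin{proof}
Choose a face $u_i$ at distance $L+1$ from each $v_i$; there are $(8(L+1))^n$ choices. Let $\mathcal A$ be the event that, for every $i$, $\Delta(J,K)$ contains a path from $v_i$ to $u_i$ within $B_{L+1}(v_i)$. It suffices to show that $\P(\mathcal A)\le\varphi_L(p)^n$.

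Condition on the couplings off $E_\Lambda$. Let $P$ be the product weight on $E_\Lambda$, and let $Z(y)$ be the conditional probability that $F(J)=y$. By~\eqref{eq:nishimori}, a pair with $F(J)=F(K)=y$ has probability $P(J)P(K)/Z(y)$. Let $W(y)$ be the sum of $P(J)P(K)$ over those pairs that lie in $\mathcal A$. Clearly $W(y)\le Z(y)^2$.

On $\mathcal A$, select simple paths from $v_i$ to $u_i$ within $B_{L+1}(v_i)$, by a rule that depends only on $\Delta(J,K)$. Exchange $J$ and $K$ along them. This is an involution that preserves $\Delta(J,K)$ and $P(J)P(K)$. It replaces $y$ by the pattern $y^*$ in which the signs at all $v_i$ and $u_i$ are reversed. Hence $W(y)=W(y^*)$, and the conditional probability of $\mathcal A$ is
\[
\sum_y\frac{W(y)}{Z(y)}\le\sum_y\min\big(Z(y),Z(y^*)\big)\le\sum_y\sqrt{Z(y)Z(y^*)} .
\]
Now average over the couplings off $E_\Lambda$, and sum out the frustrations outside $\bigcup_iB_L(v_i)$. By Cauchy--Schwarz, the result is at most the affinity between the law of $F(J)$ on $\bigcup_i B_L(v_i)$ and the same law with the signs at the $v_i$ reversed. The frustrations in different balls are independent, so this affinity is $\varphi_L(p)^n$.
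\end{proof}

\subsection{Proof of Theorem~\ref{thm:contours}}

Put $M=(10L+11)^2$ and $\eta=8(L+1)\varphi_L(p)$. By the hypothesis and the continuity of $\varphi_L$ in $p$, we can fix $L$ and then a neighborhood of $(p_0,\beta_{p_0})$ on which
\begin{equation}\label{eq:choice}
2e^2M\eta^{1/30}\le e^{-1}\qquad\text{and}\qquad 8M|\beta-\beta_p|\le1 .
\end{equation}

\paragraph{1.\ Six replicas.}
Let $X^1=J$, $X^3=K$ and $X^6=K'$. Add a $\beta_p$-replica $X^2$ in $\Lambda$ and two $\beta_p$-replicas $X^4,X^5$ in $\Lambda'$, all independent given $J$. The class $[J]_\Lambda$ determines $[J]_{\Lambda'}$. So by~\eqref{eq:nishimori}, the six configurations are independent given $[J]_\Lambda$, and $X^1$ is itself a $\beta_p$-replica in $\Lambda$. Lemma~\ref{lem:switch} applies to every pair among $X^1,X^2,X^4,X^5$: in $\Lambda$ for the pair $(X^1,X^2)$, and in $\Lambda'$ for the others.

\paragraph{2.\ The bad cluster.}
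A face is \emph{bad} if one of the $15$ pairs has an arm there. Let $\Gamma$ consist of $S$ and of all faces reached from $S$ by a chain of bad faces with steps of length at most $L+1$. Choose a maximal subset $\cN\subseteq\Gamma$ that contains a fixed face of $S$ and has mutual distances greater than $2L+2$. Every face of $\Gamma$ is within distance $2L+2$ of $\cN$, so $\cN$ is connected by steps of length at most $5L+5$. There are thus at most $(eM)^n$ possible sets $\cN$ of size $n$.

Consider a contour of any pair that comes within distance $L+1$ of $S$ or of $\cN$. If its diameter is at least $2L+2$, all its faces are bad, and it lies in $\Gamma$. It follows that every contour meeting $S\cup\bigcup_{v\in\cN}B_{L+1}(v)$ stays within distance $4L+3$ of $\cN$. For each pair, these contours therefore have at most $2M|\cN|$ edges in total. In particular $T_S\le2M|\cN|$.

Suppose that $|\cN|=n\ge2|S|$. At least $n/2$ faces of $\cN$ are bad. So there are a pair $\{i,j\}$ and a set $\cN'\subseteq\cN$ with $|\cN'|\ge n/30$ for which the following event $\mathcal B$ occurs, where $D=\bigcup_{v\in\cN'}B_{L+1}(v)$:
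\begin{itemize}
\item the pair $(X^i,X^j)$ has an arm at every face of $\cN'$;
\item for each of the $15$ pairs, the contours meeting $D$ have at most $2Mn$ edges in total.
\end{itemize}

\paragraph{3.\ The exchange.}
Fix $n$, $\cN'$ and $\{i,j\}$. If $3\in\{i,j\}$, fix $a\in\{1,2\}\setminus\{i,j\}$, and exchange $X^3$ with $X^a$ on all contours of $\Delta(X^3,X^a)$ that meet $D$. If $6\in\{i,j\}$, do the same with $X^6$ and $X^b$, for a fixed $b\in\{4,5\}\setminus\{i,j\}$.

These operations involve disjoint pairs, and together they form an involution. They preserve all classes, because contours have even degrees and the exchanged replicas belong to the same class. Each exchanged edge changes the product weight by a factor of at most $e^{2|\beta-\beta_p|}$. On $\mathcal B$ the total factor is at most $e^{8M|\beta-\beta_p|n}\le e^n$.

After the exchange, the former values of $X^i$ and $X^j$ on the edges bordering $D$ are carried by a fixed pair among $X^1,X^2,X^4,X^5$. That pair has an arm at every face of $\cN'$. Lemma~\ref{lem:switch} gives $\P(\mathcal B)\le e^n\eta^{n/30}$. Summing over $\cN$, $\cN'$ and $\{i,j\}$, and using~\eqref{eq:choice},
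\[
\P(|\cN|=n)\le15\,(eM)^n\,2^n\,e^n\,\eta^{n/30}\le15\,e^{-n}\qquad\text{for }n\ge2|S| .
\]
Since $T_S\le2M|\cN|$ for every pair, the theorem follows. \qed

\section{Gauge fixing}\label{sec:gauge}

The rest of the paper takes place on the Nishimori line. In this section we extract local functions of the couplings from the assumption $p<\pN$. A \emph{finite gauge transformation} is a map $J\mapsto J^\tau$ with $\tau_x=+1$ for all but finitely many $x$. We write $J_{[z,x]}$ for the product of the couplings along the path that goes from $z$ to $x$ first horizontally and then vertically.

\begin{lemma}\label{lem:gauge}
Let $p<\pN$. Then $m(p,\beta_p)>0$. Moreover, there are functions $G_x(J)\in\{\pm1\}$, translates of one another, such that
\[
G_x(J^\tau)=\tau_xG_x(J)
\]
for all finite gauge transformations and all $J$ in a gauge-invariant set of full $\P_p$-measure.
\end{lemma}

\begin{proof}
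Let $\theta$ be a field of independent uniform signs, independent of $J$, and let $Y=J^\theta$. By Bayes' rule,
\[
\E[\theta_0\mid Y,\theta_{\Lambda_n^c}]=\theta_0\langle\sigma_0\rangle_{\Lambda_n,\beta_p}.
\]
The left-hand side is a reverse martingale. So $\langle\sigma_0\rangle_{\Lambda_n,\beta_p}$ converges almost surely to some $M_0(J)$, and $m(p,\beta_p)=\E M_0=\E M_0^2$. Increasing $p$ amounts to adding independent noise to $Y$, which can only decrease this second moment. Hence $m(p,\beta_p)>0$ for all $p<\pN$.

Set $M_0=0$ where the limit does not exist, and let $M_x$ be its translates. A change of variables in~\eqref{eq:gibbs} gives $M_x(J^\tau)=\tau_xM_x(J)$. By ergodicity, almost surely $M_y\neq0$ for some $y$. Take the first such $y$ in a fixed enumeration of $\Z^2$, and set $G_0(J)=J_{[0,y]}\operatorname{sign}M_y(J)$.
\end{proof}

Let $\cI$ be the $\sigma$-field of events invariant under finite gauge transformations. Let $\cF\subseteq\cI$ be the $\sigma$-field generated by the frustrations. We call $p$ \emph{regular} if $\cI=\cF$ up to $\P_p$-null sets. The next result is proved in Section~\ref{sec:regular}.

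\begin{proposition}\label{prop:regular}
Almost every $p\in(0,\frac12)$ is regular.
\end{proposition}

Fix regular values $p<p'<\pN$. Define $s\in(0,\frac12)$ and $\rho=1-2s$ by $p'=s+\rho p$. If $J\sim\P_p$ and $N\sim\P_s$ are independent, then the edgewise product $J'=JN$ has law $\P_{p'}$. Below, a function ``in'' a square depends only on the edges and faces contained in that square.

\begin{lemma}\label{lem:local}
For every $\eps>0$ there are an integer $r$ and $\pm1$-valued functions $g_x(J)$ and $g'_x(J')$ of the couplings in $x+\Lambda_r$ with the following properties.
\begin{enumerate}
\item With probability at least $1-\eps$, $g_x(J)g'_x(JN)$ equals a fixed function of $F(J)$ and $N$ in $x+\Lambda_r$.
\item For each edge $xy$, with probability at least $1-\eps$, $J_{xy}g_x(J)g_y(J)$ equals a fixed function of $F(J)$ in $x+\Lambda_r$.
\item For every $w$ there is $R\ge w+r+2$ such that for all $z$ and all $x\in z+\Lambda_w$, with probability at least $1-\eps$, $J'_{[z,x]}g'_z(J')g'_x(J')$ equals a fixed function of $F(J')$ in $z+\Lambda_R$.
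\end{enumerate}
\end{lemma}

\begin{proof}
Let $G$ and $G'$ be given by Lemma~\ref{lem:gauge} at $p$ and $p'$. Choose local functions $g_0,g_0'$ that agree with $G_0,G'_0$ with probability at least $1-\eps/3$ each, and translate them. The products $J_{xy}G_xG_y$ and $J'_{[z,x]}G'_zG'_x$ are invariant under finite gauge transformations. So is $J\mapsto G_x(J)G'_x(JN)$, for almost every fixed $N$. By regularity, these three variables are almost surely functions of $F(J)$, of $F(J')$, and of $(F(J),N)$, respectively. Approximate each by a local such function, with error probability at most $\eps/3$.
\end{proof}

\section{Analysis of the labels: proof of Theorem~\ref{thm:affinity}}\label{sec:labels}

The map $F(J)\mapsto F(J)F(N)$ commutes with reversing the sign at $o$, and applying a Markov kernel can only increase an affinity. So $\varphi_L(p)$ is nondecreasing in $p$. By Proposition~\ref{prop:regular}, it suffices to prove Theorem~\ref{thm:affinity} for regular $p$. We keep $p,p',s,\rho$ as above. The parameters $\eps<\frac12$ and $w\ge r+2$ will be chosen later, in this order, and Lemma~\ref{lem:local} then supplies $r$ and $R$. We put $\delta=\sqrt\eps$.

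The squares $Q_z=z+\Lambda_w$ with $z\in w\Z^2$ are called \emph{blocks}. If $F(J)=F(K)$ in $z+\Lambda_R$, we define the \emph{labels} in $Q_z$ by
\begin{equation}\label{eq:labels}
U_x=g_x(J)\,g_x(K)\,J_{[z,x]}\,K_{[z,x]},\qquad x\in Q_z .
\end{equation}
The block is \emph{mixed} if each of the two signs occupies at least a quarter of it.

Let $\cZ\subset w\Z^2$ be a finite set with mutual distances at least $4w$. A \emph{$\cZ$-pair} is a random pair $(J,K)$ of configurations on the edges of the squares $z+\Lambda_R$, $z\in\cZ$, such that $F(J)=F(K)$ in each of these squares. Its law is otherwise arbitrary. Its \emph{cost} is
\[
D=\KL(J\|\P_p)+\KL(K\|\P_p),\qquad\text{and we put}\quad D_*=D+|\cZ| .
\]

\begin{proposition}\label{prop:mixed}
The parameters $\eps$ and $w$ can be chosen so that the following holds for every $\cZ$. If all blocks $Q_z$, $z\in\cZ$, of a $\cZ$-pair are almost surely mixed, then $D\ge100|\cZ|$.
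\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:affinity}]
Let $\omega=\sum_y\min(\pi(y),\pi(y^o))$. By Cauchy--Schwarz, $\varphi_L\le\sqrt{2\omega}$. Draw $y$ with probability $\min(\pi(y),\pi(y^o))/\omega$. Then draw $J$ and $K$ from $\P_p$ conditioned on having frustrations $y$ and $y^o$ in $B_L(o)$, respectively. Both marginals have density at most $1/\omega$ with respect to $\P_p$.

Labels are defined for all blocks whose centers lie in the annulus $R+2\le|z|\le L-R$. Let $z,z'$ be nearest neighbors of $w\Z^2$ in this annulus. On $Q_z\cap Q_{z'}$ their labels differ by the constant factor $J_{[z,z']}K_{[z,z']}$, since $F(J)=F(K)$ in $Q_z\cup Q_{z'}$. The intersection covers more than half of each block. If neither block is mixed, some site therefore carries the majority label of both. In that case the product of the two majority labels is $J_{[z,z']}K_{[z,z']}$.

Suppose that a nearest-neighbor circuit of unmixed blocks surrounds $o$. Multiplying these identities shows that $\prod_e J_eK_e=1$ along the circuit. But this product also equals the product of $F(J)_vF(K)_v$ over the enclosed faces, which is $-1$. So there is no such circuit. By planar duality, a path of mixed blocks, with diagonal steps allowed, crosses the annulus.

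For large $L$ this path has at least $\ell=\lfloor L/2w\rfloor$ distinct centers. There are at most $C8^\ell$ choices for the first $\ell$ of them, counted from the inner boundary. So some fixed choice consists of mixed blocks with probability at least $8^{-\ell}/C$. Condition on this event, and extract a set $\cZ$ of at least $\ell/16$ of these centers with mutual distances at least $4w$. We obtain a $\cZ$-pair of cost at most $2\log(C8^\ell/\omega)$. Proposition~\ref{prop:mixed} gives
\[
\log(1/\omega)\ge\tfrac{100}{32}\,\ell-\ell\log8-\log C\ge\ell-\log C. \qedhere
\]
\end{proof}

It remains to prove Proposition~\ref{prop:mixed}.

\subsection{The labels have little entropy}

In this subsection, constants depend only on $p$ and $p'$. We first need a form of the strong data processing inequality in which the noise may depend slightly on the input.

\begin{lemma}\label{lem:sdpi}
For any random pair $(J,N)$ of configurations on a finite set of edges,
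\[
\KL(JN\|\P_{p'})\le\rho\,\KL(J\|\P_p)+C\,\KL(N|J\,\|\P_s).
\]
\end{lemma}

\begin{proof}
Order the edges, and condition on the values of $J$ and $N$ before the edge $e$. Let $q$ and $q'$ be the conditional probabilities that $J_e=-1$ and that $J_eN_e=-1$. Let $a_e=\kl(q\|p)$, and let $b_e=\KL(N_e|J_e\,\|\P_s)$ under this conditioning. By Pinsker's inequality, $q'=s+\rho q+v$ with $v^2\le b_e/2$.

If $|v|\le s$, write $q'=\rho q+2s(\frac12+\frac v{2s})$ and $p'=\rho p+2s\cdot\frac12$. Joint convexity gives $\kl(q'\|p')\le\rho a_e+2v^2/s$. If $|v|>s$, then $\kl(q'\|p')\le\log(1/p')\le Cv^2$. In both cases $\kl(q'\|p')\le\rho a_e+Cb_e$. By the chain rule and convexity,
\[
\KL(JN\|\P_{p'})\le\rho\sum_e\E a_e+C\sum_e\E b_e .
\]
For the same reasons, $\sum_e\E(a_e+b_e)=\KL(J\|\P_p)+\KL(N|J\,\|\P_s)$ and $\sum_e\E a_e\ge\KL(J\|\P_p)$. Hence $\sum_e \E b_e\le\KL(N|J\,\|\P_s)$, and the lemma follows.
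\end{proof}

\begin{lemma}\label{lem:entropy}
There is $C_0=C_0(p,p')\ge1$ such that for every $\cZ$-pair and every set $\cX\subseteq\bigcup_{z\in\cZ}Q_z$ of $k$ sites at mutual distances greater than $2r+2$,
\[
H(U_\cX)\le C_0\,(D_*+\delta k).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: noise that makes $K$ exactly typical.}
We construct $N$ such that
\begin{equation}\label{eq:repair}
K':=KN\sim\P_{p'}\qquad\text{and}\qquad\KL(N|J,K\,\|\P_s)\le CD .
\end{equation}
Order the edges. Let $q_e$ be the conditional probability that $K_e=-1$ given the earlier coordinates of $K$, and let $\bar q_e=s+\rho q_e$. To produce $K'_e$, first flip $K_e$ with probability $s$. If $\bar q_e\ge p'$, reset the result to $+1$ with probability $(\bar q_e-p')/\bar q_e$. Otherwise reset it to $-1$ with probability $(p'-\bar q_e)/(1-\bar q_e)$. Fresh randomness is used at every edge.

Given the earlier coordinates of $K$ and $K'$, we have $K'_e=-1$ with probability exactly $p'$. So $K'\sim\P_{p'}$. Given $(J,K)$, the signs $N_e=K_eK'_e$ are independent, and the probability that $N_e=-1$ is within $|q_e-p|/p'$ of $s$. The edge $e$ thus contributes at most $C(q_e-p)^2\le C\,\kl(q_e\|p)$ to the relative entropy in~\eqref{eq:repair}. The chain rule completes the proof of~\eqref{eq:repair}.

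Let $J'=JN$, and define $U'_x$ by~\eqref{eq:labels} with $g',J',K'$ in place of $g,J,K$. Note that $J'K'=JK$, and that $F(J')=F(K')$ in each $z+\Lambda_R$.

\smallskip
\emph{Step 2: the noise changes few labels.}
Suppose that the identity in item 1 of Lemma~\ref{lem:local} holds at $x$ for both $(J,N)$ and $(K,N)$. Then $g_x(J)g'_x(J')=g_x(K)g'_x(K')$, and so $U_x=U'_x$.

Let $T$ be the number of $x\in\cX$ at which the identity fails for $(J,N)$. Under $\P_p\otimes\P_s$ these failures are independent and have probability at most $\eps$. By~\eqref{eq:repair}, the law of $(J,N)$ has relative entropy at most $CD$ with respect to $\P_p\otimes\P_s$. With $\lambda=\log(1/\delta)$, inequality~\eqref{eq:DV} gives
\[
\lambda\,\E T\le CD+k\log(1+\eps e^\lambda)\le CD+\delta k .
\]
The same holds for $(K,N)$. A random subset $\mathcal Y\subseteq\cX$ has entropy at most $\lambda\E|\mathcal Y|+k\log(1+e^{-\lambda})$. Taking $\mathcal Y=\{x:U_x\neq U'_x\}$ yields
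\begin{equation}\label{eq:step2}
H(U_\cX\mid U'_\cX)\le CD+3\delta k .
\end{equation}

\smallskip
\emph{Step 3: the new labels can be read from $J'$.}
For $x\in Q_z$,
\[
U'_x=\big(g'_x(J')J'_{[z,x]}\big)\cdot g'_z(K')\cdot\big(K'_{[z,x]}g'_z(K')g'_x(K')\big).
\]
The first factor is a function of $J'$, and the second is one sign per block. Since $K'$ has exactly the law $\P_{p'}$, item 3 of Lemma~\ref{lem:local} predicts the third factor from $F(K')=F(J')$, with error probability at most $\eps$. The binary entropy of $\eps$ is at most $2\delta$, so
\begin{equation}\label{eq:step3}
H(U'_\cX\mid J')\le|\cZ|\log2+2\delta k .
\end{equation}

\smallskip
\emph{Step 4: contraction.}
Apply Lemma~\ref{lem:sdpi} conditionally on $U_\cX$, which is a function of $(J,K)$. By~\eqref{eq:cond}, \eqref{eq:repair} and convexity,
\[
I(U_\cX;J')\le\KL(J'|U_\cX\,\|\P_{p'})\le\rho\,\big(D+H(U_\cX)\big)+CD .
\]
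Now $H(U_\cX)\le I(U_\cX;J')+H(U_\cX\mid U'_\cX)+H(U'_\cX\mid J')$. Together with~\eqref{eq:step2} and~\eqref{eq:step3}, this gives $(1-\rho)H(U_\cX)\le CD+|\cZ|\log 2+5\delta k$.
\end{proof}

\subsection{Induction over scales}

Since $C_0$ does not depend on $\eps$, we may now set $\kappa=\lceil3+8C_0\rceil$ and fix $\eps=\delta^2$ so small that
\begin{equation}\label{eq:epschoice}
6C_0(\kappa^2+1)\,\delta\le\tfrac1{16}.
\end{equation}
A \emph{segment} is a horizontal or vertical lattice segment contained in a block $Q_z$ with $z\in\cZ$. It is \emph{broken} if its two endpoints have different labels. A family of segments is \emph{separated} if any two of them are at distance greater than $2r+2$.

\begin{lemma}\label{lem:segments}
For every $j\ge0$, every $\cZ$-pair, and every deterministic separated family of $n$ segments of length at most $\kappa^{2j}$,
\[
\E\,\#\{\text{broken segments}\}\le\frac n{16}+\frac{\kappa^j}{\delta}\,D_* .
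\]
\end{lemma}

\begin{proof}
We use induction on $j$. Let $xy$ be an edge of a block. Since $F(J)=F(K)$ in the block,
\[
U_xU_y=\big(J_{xy}g_x(J)g_y(J)\big)\big(K_{xy}g_x(K)g_y(K)\big).
\]
So the edge can be broken only if the identity in item 2 of Lemma~\ref{lem:local} fails for $J$ or for $K$. Under $\P_p$, failures at separated edges are independent. By~\eqref{eq:DV}, the expected number of broken edges is at most $D+4\eps n$. This proves the case $j=0$.

Let $j\ge1$. Cut each segment into at most $\kappa^2$ pieces of length at most $\kappa^{2(j-1)}$, and call the endpoints of the pieces \emph{marked}. We pin marked sites one at a time, at most one per segment. At each step we pin any available site whose label has conditional entropy greater than $2C_0\delta$ given the labels pinned so far. We stop when there is no such site. The resulting set of sites is deterministic. Let $k$ be its size and $W$ the vector of its labels. The chain rule and Lemma~\ref{lem:entropy} give $2C_0\delta k\le H(W)\le C_0(D_*+\delta k)$. Therefore
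\begin{equation}\label{eq:pins}
k\le D_*/\delta\qquad\text{and}\qquad H(W)\le2C_0D_* .
\end{equation}

Discard the $k$ segments that carry a pin. At each remaining marked site $x$, let $u_x(W)$ be a most likely value of $U_x$ given $W$. This guess is wrong with probability at most $H(U_x\mid W)\le2C_0\delta$. By~\eqref{eq:epschoice}, the number $T$ of wrong guesses satisfies $3\,\E T\le n/16$. Let $n'=n'(W)$ be the number of remaining segments whose two endpoints receive different guesses. Then
\begin{equation}\label{eq:broken}
\#\{\text{broken segments}\}\le k+T+n' .
\end{equation}

In each of these $n'$ segments, choose a piece whose endpoints receive different guesses. Given $W$, the chosen pieces form a deterministic separated family. Each of them is broken or has a wrong guess at an endpoint. Given $W$, the pair $(J,K)$ is again a $\cZ$-pair. By~\eqref{eq:cond} and~\eqref{eq:pins}, its value of $D_*$ is on average at most $(1+4C_0)D_*$. We apply the induction hypothesis conditionally on $W$ and average:
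\[
\E n'-\E T\le\frac{\E n'}{16}+\frac{\kappa^{j-1}}\delta(1+4C_0)D_* .
\]
Hence $\E n'\le2\,\E T+(2+8C_0)\kappa^{j-1}D_*/\delta$. By~\eqref{eq:pins} and~\eqref{eq:broken}, the expected number of broken segments is at most $3\,\E T+(3+8C_0)\kappa^{j-1}D_*/\delta$, which completes the induction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:mixed}}

Two independent uniform sites $x,y$ of a mixed block have different labels with probability at least $3/8$. Join them by a horizontal and a vertical segment through the corner $(y_1,x_2)$. When the labels differ, one of the two segments is broken. So a segment with a uniform direction, a uniform line and two independent uniform endpoints on that line is broken with probability at least $3/16$.

Independently of $(J,K)$, choose a uniform direction and a uniform residue class modulo $2r+3$. In every block, on every line of that direction and class, choose a segment with independent uniform endpoints. This family is separated, and its expected size is $\bar n=|\cZ|(2w+1)/(2r+3)$. The expected number of broken segments is at least $3\bar n/16$.

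The least $j$ with $\kappa^{2j}\ge2w$ satisfies $\kappa^j\le\kappa\sqrt{2w}$. Averaging Lemma~\ref{lem:segments} over the family gives
\[
\frac{|\cZ|\,(2w+1)}{8\,(2r+3)}\le\frac{\kappa\sqrt{2w}}{\delta}\,\big(D+|\cZ|\big).
\]
The numbers $\kappa$, $\delta$ and $r$ do not depend on $w$. Thus $D\ge(c\sqrt w-1)|\cZ|$, and it suffices to take $w$ large. \qed

\section{Entropy of the frustrations: proof of Proposition~\ref{prop:regular}}\label{sec:regular}

We compare the entropy of the class of $J$ with the entropy of its frustrations. The computation is a form of the area theorem of coding theory~\cite{MMRU}.

Let $\mathsf T_e$ reverse the coupling at $e$, and let $\xi_e=e^{-2\beta_pJ_e}$ be the density of $\P_p\circ\mathsf T_e$ with respect to $\P_p$. Let $\psi$ be a group homomorphism defined on $\{\pm1\}^{E_{\Lambda_n}}$, and let $\pi_\psi$ be the law of $\psi(J)$. The map $\mathsf T_e$ acts on the values of $\psi$, and
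\[
\frac{d}{dp}\pi_\psi(y)=\frac1{1-2p}\sum_{e\in E_{\Lambda_n}}\big(\pi_\psi(\mathsf T_ey)-\pi_\psi(y)\big),\qquad
\frac{\pi_\psi(\mathsf T_ey)}{\pi_\psi(y)}=\E_p[\xi_e\mid\psi(J)=y].
\]
It follows that
\begin{equation}\label{eq:area}
\frac{d}{dp}H(\psi(J))=-\frac1{1-2p}\sum_{e\in E_{\Lambda_n}}\E_p\log\E_p[\xi_e\mid\psi(J)] .
\end{equation}

Let $\psi_1$ record the frustrations of the faces with all four corners in $\Lambda_n$. Let $\psi_2$ record, for every face, the product of the couplings on those of its edges that lie in $E_{\Lambda_n}$. Then $\psi_2$ consists of $\psi_1$ and $O(n)$ further signs, so
\begin{equation}\label{eq:surface}
0\le H(\psi_2(J))-H(\psi_1(J))\le Cn .
\end{equation}
The variable $\psi_1(J)$ is $\cF$-measurable. The variable $\psi_2(J)$ and the couplings off $E_{\Lambda_n}$ together determine $[J]_{\Lambda_n}$, so they generate a $\sigma$-field that contains $\cI$. Those outside couplings are independent of the couplings on $E_{\Lambda_n}$. By~\eqref{eq:area} and Jensen's inequality, the derivative in $p$ of the difference in~\eqref{eq:surface} is at least $|E_{\Lambda_n}|\,\gamma(p)$, where
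\[
\gamma(p)=\E_p\log\E_p[\xi_e\mid\cF]-\E_p\log\E_p[\xi_e\mid\cI]\ge0 .
\]
By lattice symmetry $\gamma$ does not depend on $e$. Integrating in $p$ and letting $n\to\infty$ shows that $\gamma(p)=0$ for almost every $p$. For such $p$, strict concavity of the logarithm gives $\E_p[\xi_e\mid\cI]=\E_p[\xi_e\mid\cF]$ for every edge $e$.

It remains to pass from one edge to many. Each $\mathsf T_e$ preserves both $\cI$ and $\cF$. So for $\mathcal G\in\{\cI,\cF\}$ and every bounded $h$ that does not depend on $J_e$, a change of variables gives
\[
\E_p[h\,\xi_e\mid\mathcal G]=\big(\E_p[h\mid\mathcal G]\circ\mathsf T_e\big)\cdot\E_p[\xi_e\mid\mathcal G].
\]
If the two conditional expectations of $h$ agree, then so do those of $h\xi_e$. Since $\xi_e=\cosh2\beta_p-J_e\sinh2\beta_p$, so do those of $hJ_e$. By induction they agree for every finite product of couplings, and hence for every integrable function. Thus $\cI=\cF$ up to null sets. \qed

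\end{document}
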